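\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newtheorem*{thmA}{Homogeneity Theorem}
\newtheorem*{thmB}{Main Theorem}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\fol}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\In}{\subseteq}
\DeclareMathOperator{\codim}{codim}

\title[Homogeneity in the stable range]{Homogeneity of singular Riemannian foliations in spheres: the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

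\begin{document}

\begin{abstract}
We prove that every $k$-dimensional singular Riemannian foliation of a round sphere, $k>0$, is generated by a linear group together with a foliation of a subspace of dimension less than $3k$. In particular, an irreducible singular Riemannian foliation of $\Sph^{n-1}$ is homogeneous as soon as $k\le n/3$.
\end{abstract}

\maketitle

\section{Introduction}

A singular Riemannian foliation divides a Riemannian manifold into connected submanifolds, called \emph{leaves}, which run parallel to each other but need not have the same dimension (see Section \ref{S:prelim} for the definition). The largest dimension of a leaf is the \emph{dimension} of the foliation. The basic instance is the family of orbits of a connected group of isometries, and foliations of this kind are said to be \emph{homogeneous}. Just as an action is governed locally by its slice representations, a singular Riemannian foliation is governed near each point by an \emph{infinitesimal foliation}, that is, by the cone over a singular Riemannian foliation of a round sphere. The local theory is therefore the theory of foliations of spheres.

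As recalled in \cite{Lytchak-Radeschi}, Molino conjectured that all these local models are homogeneous. This is false. Counterexamples are the octonionic Hopf fibration of $\Sph^{15}$, most of the isoparametric families of \cite{Ozeki-Takeuchi,FKM}, and most of the Clifford foliations of \cite{Radeschi-Clifford}. Still, group actions remain a principal tool of the subject. Alexandrino and Radeschi \cite{Alexandrino-Radeschi} proved another conjecture of Molino, on leaf closures, by passing to the \emph{linearized foliation}, which in each slice is the largest homogeneous subfoliation. Their argument does not need to know how much is lost in this passage. That is the question we take up here.

Homogeneity is known in several special situations. Gromoll and Grove \cite{Gromoll-Grove} proved it for regular foliations of dimension at most $3$, and by work of Wilking \cite{Wilking} and Lytchak--Wilking \cite{Lytchak-Wilking} the octonionic Hopf fibration is the only inhomogeneous regular foliation. Thorbergsson \cite{Thorbergsson} proved it for irreducible polar foliations of codimension at least $2$. The foliations defined by quadratic polynomials were classified by Mendes and Radeschi \cite{Mendes-Radeschi}. The result closest to ours is due to Radeschi \cite{Radeschi-low}, who showed that all singular Riemannian foliations of spheres with leaves of dimension at most $3$ are homogeneous. Each of these theorems either imposes a special geometry, or bounds the dimension of the leaves by a small constant.

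\medskip

We show that Molino's expectation is correct, for leaves of any dimension, once the ambient dimension is three times as large. A linear subspace is called \emph{invariant} if it is a union of leaves, and a foliation of a sphere is \emph{irreducible} if its cone has no nonzero proper invariant subspace. The leaves are never assumed to be closed.

\begin{thmA}
Let $\fol$ be an irreducible singular Riemannian foliation of the round sphere $\Sph^{n-1}$, of dimension $k\le n/3$. Then the leaves of $\fol$ are the orbits of a compact connected $k$-dimensional subgroup of $\mathsf{SO}(n)$.
\end{thmA}

This follows from a structure theorem, which holds for all foliations of spheres.

\begin{thmB}
Let $(V,\fol)$ be an infinitesimal foliation, and let $H\In \mathsf{SO}(V)$ be the connected group generated by the Killing fields tangent to the leaves. There are an orthogonal splitting $V=U\oplus W$ into invariant subspaces, and an infinitesimal foliation $(U,\G)$ whose leaves are permuted by $H$, such that:
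\begin{enumerate}
\item The leaves of $\fol$ are the sets $H\cdot(L+w)$, with $L\in\G$ and $w\in W$.
\item Either $U=0$, or $\dim U<3\dim\G\le 3\dim \fol$.
\item An open subset of $W$ is a stratum of $\fol$. Its leaves have dimension $\dim\fol-\dim\G$, and so does the image of $H$ in $\mathsf{SO}(W)$.
\end{enumerate}
\end{thmB}

The orbits of $H$ form the linearized foliation. Thus everything that linearization misses takes place in a subspace of dimension less than $3\dim\fol$. For each $k$, the classification of $k$-dimensional foliations in spheres of all dimensions is reduced to representation theory and to the classification in spheres of dimension at most $3k-2$. On arbitrary manifolds one obtains a purely numerical criterion.

\begin{corollary}\label{C:manifolds}
Let $\fol$ be a singular Riemannian foliation of a connected manifold. If every stratum $\Sigma$ satisfies
\[
\codim\Sigma\ \ge\ 3\,(\dim\fol-\dim\fol|_\Sigma),
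\]
then all infinitesimal foliations of $\fol$ are homogeneous.
\end{corollary}

For instance, a regular foliation of $\Sph^{n-1}$ of dimension at most $n/3$ is homogeneous. This part of the classification in \cite{Gromoll-Grove,Lytchak-Wilking} is recovered here without any algebraic topology. The cone over the octonionic Hopf fibration shows that the constant $3$ in Corollary \ref{C:manifolds}, and hence in the Main Theorem, cannot be lowered to $16/7$. We do not determine the best constant.

The proof of the Main Theorem has two parts. First, we show that for $\theta\ge2$ the largest stratum maximizing $\dim\Sigma-\theta\dim\fol|_\Sigma$ is open in a linear subspace $W$. For $\theta=3$, this forces the tangent spaces of the leaves at three generic points of $W$ to be linearly independent. Second, we show that such independence produces enough Killing fields.

Some of the ideas come from other areas. The first part is modelled on the maximal destabilizing subbundle of Harder and Narasimhan \cite{Harder-Narasimhan} and on Terracini's lemma for secant varieties. For representations, inequalities like the one in Corollary \ref{C:manifolds} occur in Schwarz's notion of $j$-modularity \cite{Schwarz}. The second part resembles the proof of Desargues' theorem in dimension three, and the use of separating vectors in the theory of reflexive operator spaces \cite{Larson}.

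\begin{example}
Let $\G$ be the cone over the octonionic Hopf fibration, in $U=\RR^{16}$. The group $\mathsf{Spin}(9)$ permutes its leaves, and it also acts on $W=\RR^9\otimes\RR^N$. For $N\ge 8$ the sets $\mathsf{Spin}(9)\cdot(L+w)$ form an infinitesimal foliation of dimension $7+36$ in $\RR^{16+9N}$. It is not homogeneous, because $\G$ reappears in the slice at a generic point of $W$. Hence irreducibility cannot be dropped from the Homogeneity Theorem.
\end{example}

Section \ref{S:prelim} collects the local facts that we use. In Section \ref{S:consequences} we deduce the Homogeneity Theorem and Corollary \ref{C:manifolds} from the Main Theorem. The subspace $W$ is constructed in Section \ref{S:extremal}, and the Killing fields on $W$ in Section \ref{S:three}. In Section \ref{S:proof} we extend these fields to $V$ and finish the proof of the Main Theorem.

\section{Preliminaries}\label{S:prelim}

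Let $\fol$ be a partition of a Riemannian manifold into complete, connected, injectively immersed submanifolds. A vector field is \emph{vertical} if it is tangent to these leaves everywhere. One says that $\fol$ is a \emph{singular Riemannian foliation} if each vector tangent to a leaf is the value of a smooth vertical field, and each geodesic orthogonal to a leaf at one point is orthogonal to the leaves at all of its points. The leaves are then the orbits of the flows of the smooth vertical fields. A point is \emph{regular} if its leaf has dimension $\dim\fol$.

\subsection{Infinitesimal foliations}
From now on $(V,\fol)$ denotes an \emph{infinitesimal foliation}: $V$ is a Euclidean vector space, and $\fol$ is a singular Riemannian foliation of $V$ having $\{0\}$ as a leaf. These are exactly the cones over the singular Riemannian foliations of the unit sphere. For $x\in V$ we write
\[
\V_x=T_xL_x\In V,\qquad \nu_x=\V_x^\perp,\qquad \kappa(x)=\dim\V_x,
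\]
where $L_x$ is the leaf through $x$. The orthogonal projection onto a subspace $E$ is denoted by $\pr_E$.

If $x_m\to x$, then each vector of $\V_x$ is a limit of vectors of $\V_{x_m}$. In particular $\kappa$ is lower semicontinuous. A subspace $W$ is invariant if and only if $\V_x\In W$ for all $x\in W$, and then $(W,\fol|_W)$ is an infinitesimal foliation.

The only results that we take from the literature for the proof of the Main Theorem are the following two; see \cite[Ch.~6]{Molino} and \cite[Sec.~2.3]{Alexandrino-Radeschi}.

\begin{proposition}\label{P:standard}
Let $(V,\fol)$ be an infinitesimal foliation.
\begin{enumerate}
\item The regular points form an open and dense subset of $V$.
\item For each $z\in V$ there is an infinitesimal foliation $(\nu_z,\fol_z)$ whose tangent spaces $\V^z_v$ satisfy $\V^z_v=\V_{z+v}\cap\nu_z$ for all sufficiently small $v\in\nu_z$.
\end{enumerate}
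\end{proposition}

We put $\kappa_z(v)=\dim\V^z_v$. Choose smooth vertical fields whose values at $z$ form a basis $e_1,\dots,e_r$ of $\V_z$, and let $\phi_i^t$ be their flows. The formula
\[
\Phi(t_1e_1+\dots+t_re_r+v)=\phi_1^{t_1}\circ\dots\circ\phi_r^{t_r}(z+v),\qquad v\in\nu_z,
\]
defines a diffeomorphism from a neighbourhood of $0$ onto a neighbourhood of $z$, with $d\Phi_0=\mathrm{id}$. Since the flows preserve each leaf,
\begin{equation}\label{E:chart}
\V_{\Phi(a+v)}=d\Phi_{a+v}\big(\V_z\oplus\V^z_v\big)\qquad\text{for small } a\in\V_z,\ v\in\nu_z.
\end{equation}

\subsection{Normal spaces}
The next lemma is used throughout, both for $\fol$ and for the foliations $\fol_z$. The resulting subadditivity of leaf dimensions was observed, along minimizing geodesics between leaves, in \cite{Radeschi-low}.

\begin{lemma}\label{L:symmetry}
For all $x,y\in V$ and $\lambda\ne0$:
\begin{enumerate}
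\item $x\in\nu_x$, and $y\in\nu_x$ if and only if $x\in\nu_y$.
\item $\V_{\lambda x}=\V_x$ and $\V_{x+y}\In\V_x+\V_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) Lines through the origin are orthogonal to the leaf $\{0\}$, so $x\in\nu_x$. Let $y\in\nu_x$. Following the line $x+ty$ we find $y\in\nu_{x+y}$. As $x+y\in\nu_{x+y}$, also $x\in\nu_{x+y}$. Thus the line $y+tx$ is orthogonal to a leaf at $t=1$, and therefore at $t=0$.

2) By the first part, for each $w$ the set $\{x\mid w\in\nu_x\}$ is the linear subspace $\nu_w$. Hence $\nu_{\lambda x}=\nu_x$ and $\nu_x\cap\nu_y\In\nu_{x+y}$. Now take orthogonal complements.
\end{proof}

\begin{lemma}\label{L:density}
The following hold:
\begin{enumerate}
\item For each $z$, the regular points of $\fol$ lying in $\nu_z$ form a nonempty open subset of $\nu_z$. Moreover $\dim\fol=\kappa(z)+\dim\fol_z$.
\item A continuous vector field which is tangent to the leaves on a dense set is vertical.
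\end{enumerate}
\end{lemma}
\begin{proof}
Let $v\in\nu_z$ be regular for $\fol_z$ and let $\epsilon>0$ be small. By \eqref{E:chart}, $\kappa$ is constant near the point $z+\epsilon v\in\nu_z$, with value $\kappa(z)+\dim\fol_z$. Since regular points are dense, this point is regular, and 1) follows.

A field $Y$ as in 2) is tangent to the leaves at all regular points, by continuity. Hence $\langle Y(z+\epsilon v),v\rangle=0$, and in the limit $\langle Y(z),v\rangle=0$. The vectors $v$ as above are dense in $\nu_z$, so $Y(z)\in\V_z$.
\end{proof}

\subsection{Strata}
The \emph{strata} of $\fol$ are the connected components of the level sets of $\kappa$. Let $\Sigma_z$ be the one containing $z$, and set
\[
E_z=\{v\in\nu_z\mid \V^z_v=0\},\qquad N_z=\nu_z\cap E_z^\perp .
\]
Lemma \ref{L:symmetry}, applied to $\fol_z$, shows that $E_z$ is a linear subspace and that
\begin{equation}\label{E:invariance}
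\V^z_{\lambda v+e}=\V^z_v\In N_z\qquad\text{for } v\in\nu_z,\ e\in E_z,\ \lambda\neq0 .
\end{equation}
By \eqref{E:chart}, the level set of $\kappa$ through $z$ coincides near $z$ with $\Phi(\V_z\oplus E_z)$. Consequently there are countably many strata, each is an embedded submanifold, and
\[
V=\V_z\oplus E_z\oplus N_z,\qquad T_z\Sigma_z=\V_z\oplus E_z .
\]
The three summands vary smoothly along a stratum. Since $\kappa(\lambda z)=\kappa(z)$, we have $z\in E_z$.

Put $d(z)=\dim\Sigma_z$, and let $d_z(v)$ be the dimension of the stratum of $\fol_z$ through $v$. By \eqref{E:chart} and \eqref{E:invariance}, for each $v\in\nu_z$ and all small $\epsilon\ne0$,
\begin{equation}\label{E:slice}
\kappa(z+\epsilon v)=\kappa(z)+\kappa_z(v),\qquad d(z+\epsilon v)=\kappa(z)+d_z(v).
\end{equation}

\begin{lemma}\label{L:reciprocity}
If $y\in\nu_z$, then $\kappa(z)+\kappa_z(y)=\kappa(y)+\kappa_y(z)$.
\end{lemma}
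\begin{proof}
Let $u=y-z$ and $c(t)=z+tu$. Then $u\in\nu_{c(t)}$ for all $t$, so we can define $f(t)=\kappa(c(t))+\kappa_{c(t)}(u)$. By \eqref{E:slice}, the function $\kappa\circ c$ takes the constant value $f(t_0)$ on a punctured neighbourhood of any $t_0$. Hence $f$ is locally constant, and $f(0)=f(1)$. Because $z\in E_z$ and $y\in E_y$, by \eqref{E:invariance} this is the claimed identity.
\end{proof}

\subsection{The linearized foliation}
Let $\h$ be the Lie algebra of linear vertical fields. Its elements are skew-symmetric, as $x\in\nu_x$, so they are precisely the vertical Killing fields. Let $H\In\mathsf{SO}(V)$ be the connected Lie subgroup with Lie algebra $\h$. Its orbits form an infinitesimal foliation $\fol^\ell$, with tangent spaces $\h x\In\V_x$. This is the linearization of $\fol$ at the origin considered in \cite[Sec.~2.5]{Alexandrino-Radeschi}.

\section{Homogeneity, assuming the Main Theorem}\label{S:consequences}

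\begin{proof}[Proof of the Homogeneity Theorem]
Apply the Main Theorem to the cone over $\fol$. By irreducibility $U=0$ or $U=\RR^n$, and the second case would give $n<3k$. Hence $U=0$, the leaves are the orbits of $H$, and $\dim H=k$. In particular $H$ acts irreducibly. The algebra $\h$ is the sum of its centre and of a compact semisimple algebra. By Schur's lemma the centre is either zero or spanned by a complex structure. Therefore $H$ is compact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:manifolds}]
Near a point $p$, the foliation is diffeomorphic to the product of a plaque with the infinitesimal foliation at $p$ \cite[Ch.~6]{Molino}. So the latter satisfies the same inequality for all strata near its origin, and then for all strata by rescaling. Apply the Main Theorem to it. For the stratum in item (3) the inequality reads $\dim U\ge 3\dim\G$. By item (2) we get $U=0$, and by item (1) the leaves are orbits.
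\end{proof}

\section{Extremal strata}\label{S:extremal}

Fix a real number $\theta\ge 2$ and define
\[
\chi(x)=d(x)-\theta\kappa(x),\qquad \mu_\theta(\fol)=\max_{x\in V}\chi(x).
\]
The function $\chi$ takes finitely many values and is constant on strata. A point, or a stratum, is called \emph{extremal} if $\chi$ attains its maximum there.

From two extremal strata we construct a more singular point $y$ and a less singular point $p$. They play the roles of the intersection and of the sum of two subspaces.

\begin{proposition}\label{P:sum}
Let $\Sigma,\Sigma'$ be extremal strata, possibly equal. Every nonempty open set $O\In\Sigma\times\Sigma'$ contains a pair $(z,z')$ for which there is an extremal point $p$ with
\[
d(p)\ge\dim(T_z\Sigma+T_{z'}\Sigma').
\]
\end{proposition}
\begin{proof}
Let $d,d'$ be the dimensions of the two strata, and $\kappa,\kappa'$ the dimensions of their leaves. For $(z,z')\in O$ consider the integers
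\[
i=\dim(E_z\cap E_{z'}),\quad t=\dim(\V_z\cap\V_{z'}),\quad e=\dim\pr_{E_z}(\V_{z'}),\quad e'=\dim\pr_{E_{z'}}(\V_z).
\]
They are semicontinuous, so after shrinking $O$ we may assume that they are constant. The statement is symmetric in the two strata, so we may also assume that $e'\le e$.

\smallskip
\emph{Step 1. After shrinking $O$ further, for every $(z,z')\in O$ there is $y\in E_z\cap E_{z'}$ with}
\begin{equation}\label{E:meet}
d(y)-2\kappa(y)\ge i.
\end{equation}

The set $\{(z,z',y)\mid (z,z')\in O,\ y\in E_z\cap E_{z'}\}$ is a vector bundle over $O$, with total space of dimension $d+d'+i$. Choose a nonempty connected open subset $I$ of it on which $\kappa(y)$ is constant and the map $(z,z',y)\mapsto y$ has constant rank. This map takes $I$ into a single stratum. Hence its fibre over a point $y$ of the image is a manifold of dimension at least $d+d'+i-d(y)$.

Let $(z,z',y)$ lie in this fibre. Then $z,z'\in\nu_y$. Since $\kappa_z(y)=\kappa_{z'}(y)=0$, Lemma \ref{L:reciprocity} gives
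\begin{equation}\label{E:drop}
\kappa_y(z)=\kappa-\kappa(y),\qquad \kappa_y(z')=\kappa'-\kappa(y).
\end{equation}
By \eqref{E:slice} we get $\kappa(y+\epsilon z)=\kappa$ for small $\epsilon>0$. Because $\Sigma$ is extremal, it follows that $d(y+\epsilon z)\le d$, that is, $d_y(z)\le d-\kappa(y)$. In the same way $d_y(z')\le d'-\kappa(y)$. Thus the fibre, viewed as a subset of $\nu_y\times\nu_y$, is covered by countably many products of strata of $\fol_y$, each of dimension at most $d+d'-2\kappa(y)$. Comparing with the lower bound for its dimension we obtain \eqref{E:meet}. It remains to replace $O$ by the projection of $I$, which is open.

\smallskip
\emph{Step 2. Construction of $p$.}

Fix a point $z$ which occurs as first member of a pair in $O$. Among all $z'$ with $(z,z')\in O$, choose one for which $\kappa_z(\pr_{N_z}z')$ is maximal. Let $y$ be given by Step 1, and put
\[
v=\pr_{N_z}z',\qquad p=z+\delta v,
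\]
with $\delta>0$ so small that \eqref{E:slice} holds. By semicontinuity and \eqref{E:invariance}, the stratum of $\fol_z$ through $v$ contains $E_z+\pr_{N_z}z''$ for all $z''\in\Sigma'$ near $z'$. Therefore
\begin{equation}\label{E:dp}
d(p)=\kappa+d_z(v)\ge \kappa+\dim E_z+\dim\pr_{N_z}(T_{z'}\Sigma')=\dim(T_z\Sigma+T_{z'}\Sigma').
\end{equation}
We have to show that $p$ is extremal.

The subspaces $\V_z\cap E_{z'}^\perp$ and $\V_{z'}\cap E_z^\perp$ have dimensions $\kappa-e'$ and $\kappa'-e$, and their intersection has dimension at most $t$. Both are orthogonal to $E_z+E_{z'}$, which has dimension $(d-\kappa)+(d'-\kappa')-i$. All these spaces lie in $T_z\Sigma+T_{z'}\Sigma'$. Since $e'\le e$, inequality \eqref{E:dp} yields
\begin{equation}\label{E:lower}
d(p)\ge d+d'-i-2e-t.
\end{equation}

\smallskip
\emph{Step 3. We claim that}
\begin{equation}\label{E:upper}
\kappa(p)\le\kappa+\kappa'-t-e\qquad\text{\emph{and}}\qquad \kappa(p)\le\kappa+\kappa'-\kappa(y).
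\end{equation}

For small $\epsilon>0$ let $q_\epsilon=z+\epsilon z'$. In the chart \eqref{E:chart} at $z$, write $q_\epsilon=\Phi(a_\epsilon+\epsilon v_\epsilon)$ with $a_\epsilon\in\V_z$ and $v_\epsilon\in\nu_z$. Then
\[
\V_{q_\epsilon}=d\Phi_{a_\epsilon+\epsilon v_\epsilon}\big(\V_z\oplus\V^z_{v_\epsilon}\big).
\]
As $\epsilon\to0$, the differential tends to the identity and $v_\epsilon$ tends to $\pr_{\nu_z}z'\in v+E_z$. In view of \eqref{E:invariance}, every vector of $\V_z\oplus\V^z_v$ is thus a limit of vectors of $\V_{q_\epsilon}$. On the other hand $\V_{q_\epsilon}\In\V_z+\V_{z'}$ by Lemma \ref{L:symmetry}. We conclude that
\[
\V^z_v\In N_z\cap(\V_z+\V_{z'}),\qquad\text{and}\qquad \kappa(p)\le\kappa(q_\epsilon)\quad\text{for small }\epsilon .
\]

The space $\V_z+\V_{z'}$ has dimension $\kappa+\kappa'-t$. Its projection to $N_z^\perp=\V_z\oplus E_z$ has dimension $\kappa+e$. Hence $\kappa_z(v)\le\kappa'-t-e$, which is the first inequality.

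For the second, note that $q_\epsilon\in\nu_y$. Using Lemma \ref{L:reciprocity}, then Lemma \ref{L:symmetry} for $\fol_y$, and then \eqref{E:drop}, we get
\[
\kappa(q_\epsilon)\le\kappa(y)+\kappa_y(q_\epsilon)\le\kappa(y)+\kappa_y(z)+\kappa_y(z')=\kappa+\kappa'-\kappa(y).
\]

\smallskip
\emph{Step 4. Conclusion.}

By \eqref{E:meet}, \eqref{E:lower} and the first inequality in \eqref{E:upper},
\[
\big(d(p)-2\kappa(p)\big)+\big(d(y)-2\kappa(y)\big)\ge(d-2\kappa)+(d'-2\kappa').
\]
By the second inequality in \eqref{E:upper}, and because $\theta\ge2$,
\[
-(\theta-2)\big(\kappa(p)+\kappa(y)\big)\ge-(\theta-2)(\kappa+\kappa').
\]
Adding up, we find $\chi(p)+\chi(y)\ge 2\mu_\theta(\fol)$. So $p$ is extremal, and \eqref{E:dp} completes the proof.
\end{proof}

\begin{theorem}\label{T:linear}
For every $\theta\ge2$ there is a subspace $W\In V$ such that:
\begin{enumerate}
\item $W$ and $W^\perp$ are invariant, and $W$ contains all extremal points.
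\item $\mu_\theta(\fol)=\dim W-\theta\dim\fol|_W$.
\item If $w$ is a regular point of $\fol|_W$, then $\Sigma_w$ is an open subset of $W$.
\end{enumerate}
\end{theorem}
\begin{proof}
1) Let $\Sigma$ be an extremal stratum of the largest dimension, and let $\Sigma'$ be any extremal stratum. By Proposition \ref{P:sum} we have $T_{z'}\Sigma'\In T_z\Sigma$ for a dense set of pairs $(z,z')$, and so for all pairs. Taking $\Sigma'=\Sigma$, we see that $W=T_z\Sigma$ does not depend on $z\in\Sigma$. Since $z'\in T_{z'}\Sigma'$, every extremal stratum lies in $W$. In particular $\Sigma$ is open in $W$.

Let $u\in W^\perp$. For $z\in\Sigma$ we have $u\in\nu_z$, hence $z\in\nu_u$. As $\Sigma$ spans $W$, this gives $W\In\nu_u$. By symmetry $W^\perp\In\nu_w$ for all $w\in W$. Thus both subspaces are invariant.

2) The open set $\Sigma\In W$ contains regular points of $\fol|_W$, so its leaves have dimension $\dim\fol|_W$.

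3) The function $\kappa$ is constant on a neighbourhood of $w$ in $W$, so $d(w)\ge\dim W$. By 2) the stratum $\Sigma_w$ is extremal, and by 1) it lies in $W$.
\end{proof}

We record a consequence of independent interest. It says that an irreducible foliation with small leaves also has small leaves in each slice.

\begin{corollary}
Let $\fol$ be an irreducible infinitesimal foliation of $\RR^n$, of dimension $0<k\le n/2$. Then a stratum whose leaves have dimension $k-r$ has codimension at least $rn/k$.
\end{corollary}
\begin{proof}
Take $\theta=n/k$. Since $W=0$ or $W=\RR^n$, we get $\mu_\theta(\fol)=0$. Hence the stratum has dimension at most $\theta(k-r)=n-rn/k$.
\end{proof}

\section{Three tangent spaces}\label{S:three}

The number $\mu_3(\fol)$ controls the relative position of three generic tangent spaces.

\begin{proposition}\label{P:position}
For an open and dense set of triples $(x_1,x_2,x_3)\in V^3$,
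\[
\dim(\V_{x_1}+\V_{x_2}+\V_{x_3})\ge\dim V-\mu_3(\fol).
\]
\end{proposition}
\begin{proof}
Let $n=\dim V$. The number $c=\dim(\nu_{x_1}\cap\nu_{x_2}\cap\nu_{x_3})$ is locally constant on an open and dense set of triples of regular points. Let $O$ be a nonempty open set of such triples on which $c$ is constant. The tuples $(z,x_1,x_2,x_3)$ with $(x_1,x_2,x_3)\in O$ and $z\in\bigcap_j\nu_{x_j}$ form a manifold of dimension $3n+c$. On some nonempty open subset of it, $z$ stays in a single stratum $\Sigma$. By Lemma \ref{L:symmetry} this subset is contained in
\[
\{(z,x_1,x_2,x_3)\mid z\in\Sigma,\ x_1,x_2,x_3\in\nu_z\},
\]
which is a manifold of dimension $3n+d(z)-3\kappa(z)$. Hence $c\le\mu_3(\fol)$.
\end{proof}

\begin{proposition}\label{P:Desargues}
Let $k=\dim\fol$, and suppose that $\dim(\V_x+\V_y+\V_w)=3k$ for a dense set of triples $(x,y,w)$. Then $\dim\h=k$, and $\V_z=\h z$ for all $z\in V$.
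\end{proposition}
\begin{proof}
The triples in the hypothesis consist of regular points and form an open set. Call a pair $(x,y)$ \emph{good} if any two of the spaces $\V_x$, $\V_y$, $\V_{x+y}$ span a space of dimension $2k$. The good pairs form an open and dense subset of $V^2$. For such a pair, $\V_{x+y}\In\V_x\oplus\V_y$ is the graph of a linear isomorphism
\[
\tau_{xy}:\V_x\to\V_y,\qquad \V_{x+y}=\{u+\tau_{xy}u\mid u\in\V_x\},
\]
which depends smoothly on $(x,y)$.

Let $\Omega$ be the open and dense set of triples $(x,y,w)$ such that $\V_x+\V_y+\V_w$ has dimension $3k$ and the pairs $(x,y)$, $(x,w)$, $(x,y+w)$ are good. We claim that
\begin{equation}\label{E:additive}
\tau_{x,y+w}=\tau_{xy}+\tau_{xw}\qquad\text{on }\Omega.
\end{equation}
Let $u\in\V_x$. As $\V_{y+w}\In\V_y+\V_w$, we can write $\tau_{x,y+w}u=b+c$ with $b\in\V_y$ and $c\in\V_w$. Then
\[
u+b+c\in\V_{x+y+w}\In\V_{x+y}+\V_w\In\V_x\oplus\V_y\oplus\V_w.
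\]
The last sum is direct, so $u+b\in\V_{x+y}$, which means that $b=\tau_{xy}u$. Exchanging $y$ and $w$ gives $c=\tau_{xw}u$, and \eqref{E:additive} is proved.

By Baire's theorem we can fix $x$ such that the open set $\Omega_x=\{(y,w)\mid (x,y,w)\in\Omega\}$ is dense in $V^2$. Then $D=\{y\mid (x,y)\text{ is good}\}$ is open and dense in $V$. For $u\in\V_x$ define a smooth map $Y:D\to V$ by $Y(y)=\tau_{xy}u$. Differentiating \eqref{E:additive} in $y$ and in $w$, we get $dY_y=dY_{y+w}=dY_w$ on $\Omega_x$. By continuity $dY_y=dY_w$ for all $y,w\in D$. Thus
\[
Y(y)=B_uy+a(y),
\]
where $B_u$ is linear and $a$ is locally constant. For $\lambda$ near $1$ the vector $Y(\lambda y)=\lambda B_uy+a(y)$ lies in $\V_{\lambda y}=\V_y$, so $a(y)\in\V_y$. Every ball contains two points whose tangent spaces intersect trivially. Therefore $a=0$, and $B_uy=\tau_{xy}u$ on $D$.

By Lemma \ref{L:density} we have $B_u\in\h$. Conversely, let $B\in\h$ and $y\in D$. From $Bx\in\V_x$, $By\in\V_y$ and $Bx+By\in\V_{x+y}$ we get $By=\tau_{xy}(Bx)$, so $B=B_{Bx}$. Hence $u\mapsto B_u$ is an isomorphism $\V_x\to\h$, and $\h y=\V_y$ for $y\in D$.

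It follows that the orbit foliation $\fol^\ell$ has dimension $k$, and that $\h y=\V_y$ at each of its regular points. Finally, let $z\in V$ be arbitrary, and let $y\in(\h z)^\perp$ be regular for $\fol^\ell$. Then $z\in(\h y)^\perp=\nu_y$, and so $y\in\nu_z$. By Lemma \ref{L:density}, applied to $\fol^\ell$, such points $y$ span $(\h z)^\perp$. Thus $\V_z\In\h z$, and equality holds.
\end{proof}

\section{The splitting}\label{S:proof}

Let $W$ be the subspace given by Theorem \ref{T:linear} for $\theta=3$. Put $U=W^\perp$ and $k_W=\dim\fol|_W$. In this section the letter $v$ always denotes a point of $U$, and $w$ a point of $W$.

Each stratum of $\fol|_W$ is contained in a stratum of $\fol$, so
\[
\mu_3(\fol|_W)\le\mu_3(\fol)=\dim W-3k_W.
\]
By Proposition \ref{P:position}, the foliation $\fol|_W$ satisfies the hypothesis of Proposition \ref{P:Desargues}. Hence the algebra $\g\In\mathfrak{so}(W)$ of its linear vertical fields has dimension $k_W$, and $\V_w=\g w$ for all $w\in W$.

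Call a pair $(w,w')$ \emph{free} if the map $(B,B')\mapsto Bw+B'w'$ is injective on $\g\times\g$. The free pairs form a Zariski open subset of $W^2$, which is nonempty by the independence of generic tangent spaces. Let $W^\circ$ be the set of points belonging to some free pair. It is open and dense in $W$, it is invariant under rescaling, and it consists of regular points of $\fol|_W$. Any two of its points have a common free partner.

By Lemma \ref{L:symmetry} we have $\V_{v+w}\In U+\g w$. So, for $w\in W^\circ$, the space $\V_{v+w}$ is identified with
\[
\Lambda_v=\{(a,B)\in U\times\g\mid a+Bw\in\V_{v+w}\}.
\]

\begin{lemma}\label{L:Lambda}
The space $\Lambda_v$ does not depend on $w\in W^\circ$. Moreover, for $\epsilon>0$ one has $(a,B)\in\Lambda_{\epsilon v}$ if and only if $(a/\epsilon,B)\in\Lambda_v$.
\end{lemma}
\begin{proof}
Let $(w,w')$ be free, and let $a+Bw'\in\V_{v+w'}$. Since $\V_{v+w'}\In\V_{v+w}+\V_{w'-w}$, we can write
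\[
a+Bw'=(a_1+B_1w)+B_2(w'-w),\qquad a_1+B_1w\in\V_{v+w},
\]
with $a_1\in U$ and $B_1,B_2\in\g$. Then $a_1=a$, and freeness gives $B_1=B_2=B$. So $a+Bw\in\V_{v+w}$. The roles of $w$ and $w'$ are symmetric, and common partners exist, so the first claim follows. The second follows from the first and from $\V_{\epsilon v+w}=\V_{v+w/\epsilon}$.
\end{proof}

For $w\in W^\circ$, Theorem \ref{T:linear} gives $N_w=U$. Let $\G$ be the restriction of $\fol_w$ to its invariant subspace $N_w$, and let $\U_v$ denote the tangent space of the leaf of $\G$ at $v$. For small $\epsilon>0$ we have $\U_v=\V_{w+\epsilon v}\cap U$. By Lemma \ref{L:Lambda},
\begin{equation}\label{E:G}
\U_v=\{a\mid (a,0)\in\Lambda_v\}=\V_{v+w'}\cap U\qquad\text{for all } v\in U,\ w'\in W^\circ .
\end{equation}
In particular $\G$ does not depend on $w$, and its leaves are permuted by $H$. By Lemma \ref{L:density},
\begin{equation}\label{E:dimension}
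\dim\fol=k_W+\dim\G.
\end{equation}

\begin{proposition}\label{P:tangent}
The following hold:
\begin{enumerate}
\item Restriction to $W$ maps $\h$ onto $\g$.
\item $\V_{v+w}=\U_v+\h(v+w)$ for all $v\in U$ and $w\in W$.
\end{enumerate}
\end{proposition}
\begin{proof}
1) We linearize a vertical field in the direction of $U$, in the spirit of \cite[Sec.~2.5]{Alexandrino-Radeschi}. Fix $B\in\g$ and $w\in W^\circ$, and choose a smooth vertical field $X$ with $X(w)=Bw$. Let $C=\pr_U\circ dX_w|_U$. For $v\in U$ write
\[
X(w+\epsilon v)=a_\epsilon+B_\epsilon w,\qquad (a_\epsilon,B_\epsilon)\in\Lambda_{\epsilon v}.
\]
By Lemma \ref{L:Lambda} we have $(a_\epsilon/\epsilon,B_\epsilon)\in\Lambda_v$. Letting $\epsilon\to0$ gives $(Cv,B)\in\Lambda_v$. Hence the linear field $C\oplus B$ is tangent to the leaves on $U+W^\circ$. By Lemma \ref{L:density} it belongs to $\h$.

2) For $x=v+w$ put $\V'_x=\U_v+\h x$ and $\nu'_x=(\V'_x)^\perp$. If $X$ is a smooth vertical field of $\G$, then by \eqref{E:G} and Lemma \ref{L:density} the field $v+w\mapsto X(v)$ is vertical for $\fol$. Thus $\V'_x\In\V_x$ for every $x$.

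By \eqref{E:G}, we have $\kappa(v+w)\le\dim\U_v+k_W$ for $w\in W^\circ$, and by semicontinuity for all $w\in W$. By 1), we have $\dim\V'_{v+w}\ge\dim\U_v+\dim\g w$. Hence $\V'_x=\V_x$ whenever $\pr_Wx$ is regular for $\fol|_W$.

Now let $x=v+w$ be arbitrary. By Lemma \ref{L:symmetry} for $\G$, and by the skew-symmetry of $\h$, the conditions $y\in\nu'_x$ and $x\in\nu'_y$ are equivalent. Consider the points $y\in\nu'_x$ for which $\pr_Wy$ is regular for $\fol|_W$. They form an open subset of $\nu'_x$. It is nonempty by Lemma \ref{L:density} for $\fol|_W$, because $\nu_w\cap W\In\nu'_x$. For each such $y$ we have $x\in\nu'_y=\nu_y$, and so $y\in\nu_x$. Therefore $\nu'_x\In\nu_x$, and $\V'_x=\V_x$.
\end{proof}

It remains to collect these results.

\begin{proof}[Proof of the Main Theorem]
We use the subspaces $U$, $W$ and the foliation $\G$ constructed above.

Since $H$ permutes the leaves of $\G$, the sets $H\cdot(L+w)$ are the orbits of the flows of two families of vertical fields: the elements of $\h$, and the fields $v+w\mapsto X(v)$ with $X$ smooth and vertical for $\G$. By Proposition \ref{P:tangent} these fields span $\V_x$ at every point. So each orbit is open in a leaf of $\fol$, and equals it because the leaf is connected. This proves (1).

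Suppose that $U\ne0$. Then $\fol$ has regular points outside $W$, and by Theorem \ref{T:linear} they are not extremal. This means that
\[
\dim V-3\dim\fol<\dim W-3k_W.
\]
In view of \eqref{E:dimension} we obtain $\dim U<3\dim\G\le3\dim\fol$, which is (2).

Finally, (3) follows from Theorem \ref{T:linear}, equation \eqref{E:dimension} and the first part of Proposition \ref{P:tangent}, since $\dim\g=k_W$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexandrino-Radeschi}
M. M. Alexandrino and M. Radeschi, \emph{Closure of singular foliations: the proof of Molino's conjecture}, Compos. Math. \textbf{153} (2017), 2577--2590.

\bibitem{FKM}
D. Ferus, H. Karcher and H. F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. \textbf{177} (1981), 479--502.

\bibitem{Gromoll-Grove}
D. Gromoll and K. Grove, \emph{The low-dimensional metric foliations of Euclidean spheres}, J. Differential Geom. \textbf{28} (1988), 143--156.

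\bibitem{Harder-Narasimhan}
G. Harder and M. S. Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. \textbf{212} (1975), 215--248.

\bibitem{Larson}
D. R. Larson, \emph{Reflexivity, algebraic reflexivity and linear interpolation}, Amer. J. Math. \textbf{110} (1988), 283--299.

\bibitem{Lytchak-Radeschi}
A. Lytchak and M. Radeschi, \emph{Algebraic nature of singular Riemannian foliations in spheres}, J. Reine Angew. Math. \textbf{744} (2018), 265--273.

\bibitem{Lytchak-Wilking}
A. Lytchak and B. Wilking, \emph{Riemannian foliations of spheres}, Geom. Topol. \textbf{20} (2016), 1257--1274.

\bibitem{Mendes-Radeschi}
R. A. E. Mendes and M. Radeschi, \emph{Singular Riemannian foliations and their quadratic basic polynomials}, Transform. Groups \textbf{25} (2020), 251--277.

\bibitem{Molino}
P. Molino, \emph{Riemannian foliations}, Progress in Mathematics, vol. 73, Birkh\"auser, Boston, 1988.

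\bibitem{Ozeki-Takeuchi}
H. Ozeki and M. Takeuchi, \emph{On some types of isoparametric hypersurfaces in spheres I}, T\^ohoku Math. J. \textbf{27} (1975), 515--559.

\bibitem{Radeschi-low}
M. Radeschi, \emph{Low dimensional singular Riemannian foliations in spheres}, arXiv:1203.6113.

\bibitem{Radeschi-Clifford}
M. Radeschi, \emph{Clifford algebras and new singular Riemannian foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014), 1660--1682.

\bibitem{Schwarz}
G. W. Schwarz, \emph{Lifting differential operators from orbit spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{28} (1995), 253--305.

\bibitem{Thorbergsson}
G. Thorbergsson, \emph{Isoparametric foliations and their buildings}, Ann. of Math. (2) \textbf{133} (1991), 429--446.

\bibitem{Wilking}
B. Wilking, \emph{Index parity of closed geodesics and rigidity of Hopf fibrations}, Invent. Math. \textbf{144} (2001), 281--295.

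\end{thebibliography}

\end{document}
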